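\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\eP}{\mathcal P}
\newcommand{\eH}{\mathcal H}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Cr}{\mathbf{Cr}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Random Morse complexes and Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u^\ve$ be a Gaussian superposition of Laplace eigenfunctions of wavelength about $\ve$ on a closed oriented Riemann manifold $(M,g)$, defined by a positive band limited weight. Its Morse complex is a finite sequence of integer matrices. We declare the critical points orthonormal and prove that, as $\ve\to0$, the Hodge theory of this complex converges to that of $(M,g)$, in every dimension and every degree. The norms on cohomology converge, and the Laplacians converge in the strong resolvent sense. The normalizing constants do not depend on the manifold, and in the middle degree no normalization is needed. In degree zero the whole low spectrum converges. Consequently, the unlabelled graph of minima and index one saddles of a single sample asymptotically determines $(M,g)$.
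\end{abstract}

\maketitle
\tableofcontents

\section{Overview}

\subsection{The setup}
Let $(M,g)$ be a closed, connected, oriented Riemann manifold of dimension $m\ge2$ and volume $1$. Let $(\Psi_j)_{j\ge0}$ be an orthonormal basis of Laplace eigenfunctions, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Fix an even Schwartz function $w$ such that
\[
w>0,\qquad \operatorname{supp}\widehat w\subset[-1,1]. \tag{$*$}
\]
For instance, convolve a Gaussian with $|\widehat h|^2$, where $0\ne h\in C_0^\infty(-\frac12,\frac12)$ is real. We study the random function
\[
u^\ve=\sum_{j\ge0}X_j\,w\bigl(\ve\sqrt{\lambda_j}\bigr)^{1/2}\Psi_j,
\]
where the $X_j$ are independent standard Gaussians.

Nicolaescu \cite{N} asked how to recover the geometry of $M$ from $u^\ve$ as $\ve\to0$. He proved that the expected distribution of the critical values has a limit that does not see $g$. He also proved that $g$ and its curvature can be read from the covariances of the derivatives of $u^\ve$. The second result uses the law of $u^\ve$ and the differential structure of $M$, and it involves no Morse theory. We ask what can be recovered from the Morse complex of \emph{one} sample.

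For small $\ve$ the gradient flow of $u^\ve$ is a.s.\ Morse--Smale; see Proposition \ref{p:basic}. Let $\Cr_k$ be the set of critical points of index $k$. Orient the unstable manifolds, using the standard orientation for minima and the orientation of $M$ for maxima. For $p\in\Cr_k$ and $q\in\Cr_{k-1}$, let $n(p,q)$ be the signed number of descending flow lines from $p$ to $q$. Put
\[
C^k=\bR^{\Cr_k},\qquad dc(p)=\sum_qn(p,q)c(q),\qquad \langle c,c'\rangle=\sum_pc(p)c'(p).
\]
We identify chains with cochains, so the boundary operator $\pa$ is the transpose of $d$. The cohomology of $(C^\bullet,d)$ is canonically $H^\bullet(M;\bR)$. For a class $\alpha$, let $\|\alpha\|_{\rm Morse}$ be the least $\ell^2$-norm of a cocycle representing it. Let $\|\alpha\|_{\rm Hodge}$ be the $L^2$-norm of its harmonic form.

The \emph{Morse graph} $G^\ve$ has the minima as vertices. Each $p\in\Cr_1$ is an edge, joining the ends of its two descending flow lines. The operator $\pa d$ on $C^0$ is the Laplacian of this graph. These objects carry no positions, lengths, volumes or critical values.

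\subsection{Statements of the main results}
All limits of random quantities are in probability, as $\ve\to0$. We write $\delta$ for the codifferential of $g$, and $\eP^k$ for the linear span of the eigenforms of degree $k$.

\begin{theorem}[\textbf{Convergence of Hodge theory}]\label{t:main}
There are positive constants $a_0,\dots,a_m$, depending only on $m$ and $w$, with
\begin{equation}\label{e:dual}
a_k\,a_{m-k}=1,
\end{equation}
such that the following hold for every $(M,g)$.

\smallskip
\noindent(a) For every $k$ and every $\alpha\in H^k(M;\bR)$,
\[
\ve^{m-2k}\|\alpha\|^2_{\rm Morse}\longrightarrow a_k\|\alpha\|^2_{\rm Hodge}.
\]

\noindent(b) On $C^k$ define
\[
(c,c')_\ve=\frac{\ve^{m-2k}}{a_k}\langle c,c'\rangle,\qquad
L_k=\frac{a_k}{\ve^2a_{k+1}}\,\pa d\quad(k<m).
\]
There are random linear maps $Z:\eP^k\to C^k$ which, with probability tending to $1$, commute with $d$ and induce the canonical isomorphism in cohomology. For all $\theta,\theta'\in\eP^k$ and all continuous $\varphi:[0,\infty)\to\bR$ vanishing at infinity, they satisfy
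\[
(Z\theta,Z\theta')_\ve\to(\theta,\theta')_{L^2},\qquad
\bigl\|\varphi(L_k)Z\theta-Z\varphi(\delta d)\theta\bigr\|_\ve\to0 .
\]
\end{theorem}

Thus every eigenvalue of $\delta d$ on $k$-forms is a limit of eigenvalues of $L_k$, with at least the same multiplicity. If $m=2k$, then \eqref{e:dual} gives $a_k=1$, so
\[
\|\alpha\|_{\rm Morse}\to\|\alpha\|_{\rm Hodge}
\]
with no normalization at all.

Part (a) for $k=0$ says that the number $\nu$ of minima satisfies $\ve^m\nu\to a_0$. In this degree there are no other low eigenvalues.

\begin{theorem}[\textbf{The spectrum of the Morse graph}]\label{t:graph}
Set $\kappa=a_0^{1-2/m}/a_1$, and let $0=\lambda_0(G^\ve)\le\lambda_1(G^\ve)\le\cdots$ be the eigenvalues of the graph Laplacian. For every $j$,
\[
\kappa\,\nu^{2/m}\lambda_j(G^\ve)\longrightarrow\lambda_j .
\]
Moreover, let $\varphi$ be continuous with compact support, and let $K_\varphi$ be the kernel of $\varphi(\Delta_g)$. Then the matrix $\Phi=\nu\,\varphi(\kappa\nu^{2/m}\pa d)$ satisfies
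\begin{equation}\label{e:kernel}
\frac1{\nu^2}\sum_{p,q\in\Cr_0}\bigl|\Phi(p,q)-K_\varphi(p,q)\bigr|^2\longrightarrow0 .
\end{equation}
\end{theorem}

The matrix $\Phi$ is computed from the abstract graph; not even $\ve$ is needed.

\begin{corollary}[\textbf{Reconstruction from one sample}]\label{c:rec}
For every $\eta>0$ there are $t>0$ and $\varphi$ such that, with probability tending to $1$,
\[
\bigl|\,4t\log|\Phi(p,q)|+\dist_g(p,q)^2\,\bigr|<\eta
\]
for all but a fraction $\eta$ of the pairs of minima. If $(M,g)$ and $(M',g')$ are not isometric, there is a property of abstract finite graphs whose probability tends to $1$ for the Morse graph of $M$ and to $0$ for that of $M'$.
\end{corollary}

\subsection{Some perspective}
Witten \cite{W} and Helffer--Sj\"ostrand \cite{HS} obtained the Morse complex as a limit of the deformed de Rham complex. In their limit the nonzero Hodge spectrum disappears. Theorem \ref{t:main} goes in the other direction: the Morse complex of a rapidly oscillating random function retains that spectrum.

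Dodziuk and Patodi \cite{DP} approximated the Hodge spectrum by simplicial cochains, but their inner product is computed from $g$. With unit weights, Mantuano \cite{Ma} obtained the spectrum up to bounded factors. Exact limits are known for graph Laplacians of random point clouds \cite{GGHS,AV}. Recently the metric \cite{DGM} and the first homology \cite{Go} of a manifold were recovered from random geometric graphs of bounded mean degree. We know of no earlier exact limit in all degrees for a complex with unit weights, and of none in any degree for Morse complexes.

The scheme of the proof comes from stochastic homogenization. We use stationary correctors and the div--curl argument of Murat and Tartar; see \cite{JKO}. The identity \eqref{e:dual} is an instance of the duality of Keller and Dykhne, which here is induced by $u\mapsto-u$. Uniformly elliptic equations for differential forms were homogenized by Dario \cite{Da}. Gradient flows of another Gaussian field were studied in \cite{NSV}, and Corollary \ref{c:rec} is in the spirit of \cite{BBG}.

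The new difficulty is that we have no moment bound of any order for $n(p,q)$ in the intermediate degrees. So there is no ellipticity, and no useful bound on the volumes of unstable manifolds. We replace the unstable manifolds by sums of straight simplices indexed by chains of critical points. We then collapse to a point each region where the complex is large. This keeps the chain map identities exact and removes all large coefficients.

Two limitations should be stated. For $1\le k\le m-2$ we do not exclude additional low eigenvalues of $L_k$, which might be localized in the collapsed regions. Also, our proof uses $(*)$, so it does not cover all the weights in \cite{N}. In particular it does not cover $w(t)=e^{-t^2}$.

\subsection{The organization of the paper}
Section \ref{s:proofs} proves the main results; its core is Lemma \ref{l:key}. Section \ref{s:ex} contains examples. Appendix \ref{a:flow} establishes the basic properties of the random gradient flow, and Appendix \ref{a:isl} bounds the collapsed regions.

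\subsection{Notations}
\begin{enumerate}
\item $B(x,r)$ is an open ball, and $B_r=B(0,r)\subset\bR^m$.
\item $\Lambda^k$ is the space of constant $k$-forms on $\bR^m$.
\item $C,c$ denote positive constants that do not depend on $\ve$.
\item $O_\bP(1)$ denotes a tight family of random variables.
\end{enumerate}

\section{Proofs}\label{s:proofs}

\subsection{The local structure of the flow}
We treat two situations together. In the first, $X$ is $M$ with the metric $\ve^{-2}g$, and $f=\ve^{m/2}u^\ve$. In the second, $X=\bR^m$ and $f$ is the stationary Gaussian field with spectral density $(2\pi)^{-m}w(|\xi|)$. Distances are measured in $X$. All estimates are uniform in the base point and in small $\ve$.

The covariance of $f$ is the kernel of $w(\sqrt{\Delta_X})$. This has two standard consequences.
\begin{itemize}
\item[(G1)] The restrictions of $f$ to sets at distance $>1$ are independent. This follows from $(*)$ and finite propagation speed.
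\item[(G2)] In normal coordinates, the field on $M$ converges in law in $C^\infty_{\rm loc}$ to the field on $\bR^m$, uniformly in the base point. This follows from the semiclassical functional calculus \cite[Thm.~14.9]{Z}.
\end{itemize}

Call the ball $B=B(x,10R)$ \emph{confining} if
\[
\inf\Bigl\{\int_\gamma|\nabla f|\,ds:\ \gamma\subset\overline B\text{ a curve},\ \diam\gamma\ge R/2\Bigr\}>2\max_{\overline B}|f| .
\]
This is an open condition. It implies that every flow line meeting $B(x,9R)$ has diameter at most $R/2$.

\begin{proposition}\label{p:basic}
(a) The number of critical points in a unit ball has uniformly bounded moments of all orders.

\noindent(b) In $\bR^m$, the ball $B_{10R}$ fails to be confining with probability $O(e^{-cR})$.

\noindent(c) Almost surely, $f$ is Morse--Smale.
\end{proposition}

The proof is in Appendix \ref{a:flow}. By (b), in $\bR^m$ all flow lines are bounded and the Morse complex is locally finite.

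The main results do not depend on the orientations chosen at points of index $1,\dots,m-1$. We choose them by independent fair coins. Let $\ell(p)$ be the supremum of the distances from $p$ to points of $W^u(p)\cup W^s(p)$. The \emph{Morse data} consist of the critical points, their indices, and the numbers $\ell(p)$ and $n(p,q)$. In $\bR^m$ they form a stationary ergodic process. We use two facts about Morse--Smale gradient flows.
\begin{itemize}
\item[(F1)] The unstable manifolds are the cells of a CW decomposition whose cellular complex is the Morse complex. The closure of a cell is a union of cells \cite{Q}.
\item[(F2)] If $B(x,10R)$ is confining, then the Morse data in $B(x,8R)$ depend continuously on the function and the metric in $B(x,10R)$. In particular the $n(p,q)$ are locally constant. This is transversality together with compactness up to broken flow lines \cite{Sc}.
\end{itemize}
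Fact (F1) applies to $\bR^m$ because the restriction of $f$ to a large ball extends to a Morse--Smale function on a flat torus. It implies that the constant $\mathbf1\in C^0$ is a cocycle and that the sum $\mu\in C^m$ of the maxima is a fundamental cycle.

A \emph{reduced cycle} is a finite cycle whose coefficients, in degree $0$, have sum zero. In $\bR^m$ we have the following local exactness property.
\begin{itemize}
\item[(F3)] Suppose that $\ell(q)\le s$ whenever $W^u(q)$ meets $B(x,r+s)$. Then every reduced cycle supported in $B(x,r)$ bounds a chain supported in $B(x,r+3s)$.
\end{itemize}
Indeed, the cycle lives in a subcomplex contained in the contractible set $B(x,r+s)$. This set lies in turn in a subcomplex contained in $B(x,r+3s)$.

Fix $R\ge2$ and an integer $N$. Call a critical point $p$ \emph{tame} if
\begin{itemize}
\item $\ell(p)\le R$;
\item $B(p,R)$ contains at most $N$ critical points;
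\item all incidence numbers involving $p$ have absolute value at most $N$.
\end{itemize}
Otherwise $p$ is \emph{wild}. An \emph{island} is a connected component of the union of the balls $B(p,\ell(p)+R)$ over the wild points $p$. Tame points have bounded density.

\begin{lemma}\label{l:isl}
Let $A\ge2$. For every large $R$ and every $N\ge N(R)$, with thresholds depending only on $m,w,A$, there is a random open set $U\subset X$ with these properties.

\noindent(a) For each island $I$, the $(A\diam I)$-neighborhood of $I$ lies in $U$.

\noindent(b) Let $W(x)$ be $R$ plus the largest diameter of a component of $U$ meeting $\overline{B(x,R)}$. Then $\bP(W(x)>t)\le Ce^{-ct}$.
\end{lemma}

The proof is in Appendix \ref{a:isl}. We fix $A=A(m)$, as specified in the proof of Lemma \ref{l:key}, and then we fix $R$ and $N$. By avoiding countably many values of $R$, we arrange that in $\bR^m$ a.s.\ none of the equalities
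\[
\ell(p)=R,\quad |p-q|=R,\quad |p-q|=\ell(p)+R,\quad |p-q|=\ell(p)+\ell(q)+2R
\]
occurs. The partition of the critical points into islands is then a.s.\ stable under small perturbations.

\subsection{From forms to cochains}
Embed $M$ in a Euclidean space, and extend forms to a tubular neighborhood by pulling back under the retraction. If $p$ lies in an island, let $\tilde p$ be the barycenter of the critical points of that island. Otherwise let $\tilde p=p$. Square brackets denote affine simplices. On $M$ we work on the event $\max W\le\log^2(1/\ve)$, whose probability tends to $1$. Off this event, all the maps below are set to zero.

For $p\in\Cr_k$ define
\begin{align*}
S(p)&=\sum_{p=p_k,\dots,p_0}n(p_k,p_{k-1})\cdots n(p_1,p_0)\,[\tilde p_k,\dots,\tilde p_0],\\
S^*(p)&=\sum_{p_m,\dots,p_k=p}n(p_m,p_{m-1})\cdots n(p_{k+1},p_k)\,[\tilde p_m,\dots,\tilde p_k],
\end{align*}
where $p_i\in\Cr_i$. A sequence with nonzero coefficient is called a \emph{flag}. The relations $\pa^2=0$, $d\mathbf1=0$ and $\pa\mu=0$ give
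\[
\pa S(p)=S(\pa p),\qquad \pa S^*(p)=(-1)^{m-k}S^*(dp).
\]
The map $S$ preserves the augmentation and is carried by convex neighborhoods of the cells. By the acyclic carrier theorem it induces the canonical isomorphism in homology. In particular $S(\mu)=S^*(\mathbf1)$ is a fundamental cycle, locally finite in the case of $\bR^m$.

For a $k$-form $\theta$, put
\[
Z_0\theta(p)=\int_{S(p)}\theta,\qquad Y_0\theta(p)=(-1)^{k(m-k)}\int_{S^*(p)}*\theta .
\]
Here $*$ and the codifferential $\delta_X$ refer to the metric of $X$. Stokes' formula gives
\begin{equation}\label{e:chain}
dZ_0=Z_0d,\qquad \pa Y_0=Y_0\delta_X .
\end{equation}

By (F1), all members of a flag through $p$ lie within distance $\ell(p)$ of $p$. So \emph{a flag with a wild member collapses to one point}. Only flags of tame points contribute simplices of positive dimension. It follows that
\begin{equation}\label{e:bound}
|Z_0\theta(p)|+|Y_0\theta(p)|\le CW(p)^m\sup_{B(p,CW(p))}|\theta| .
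\end{equation}

We next introduce the correctors. A \emph{local rule} $b$ assigns to $p\in\Cr_l$ a number $b(p)$ with two properties. It is a bounded continuous function of the Morse data in a ball of fixed radius, recentered at $p$. For some constant $\rho$, it vanishes unless
\[
\ell(p)+\sum_q\bigl(|n(p,q)|+|n(q,p)|\bigr)\le\rho .
\]
Then $db$ and $\pa b$ are bounded at each point by a multiple of the number of critical points within distance $\rho$.

Fix a positively oriented orthonormal frame field on $M$ that is continuous off a closed null set. A linear map $\omega\mapsto b_\omega$ from $\Lambda^k$ to local rules defines an operator $b$ on $k$-forms. To compute $b\theta(p)$, read $\theta(p)$ and the Morse data in the normal coordinates of $X$ given by the frame at $p$, and apply $b_{\theta(p)}$.

On $\bR^m$, a \emph{stationary cochain} is a measurable, translation equivariant function of the Morse data with values in cochains. Set
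\[
\lla c,c'\rra=\bE\sum_{p\in[0,1)^m}c(p)c'(p).
\]

\begin{lemma}\label{l:lln}
Let $P,Q$ be operators of the form $Z_0$, $Y_0$, $b$, $db$ or $\pa b$, with values in the same degree. For smooth forms $\theta,\theta'$ on $M$ of degrees $k,k'$,
\[
\ve^{m-k-k'}\langle P\theta,Q\theta'\rangle\longrightarrow\int_M\lla P\theta(x),Q\theta'(x)\rra\,dV_g(x).
\]
On the right, $\theta(x)$ and $\theta'(x)$ are regarded as constant forms on $\bR^m$ by means of the frame.
\end{lemma}

\begin{proof}
Up to a factor $1+o(1)$, the left side is $\int_MF_\ve(x)\,dV_g$, where $F_\ve(x)$ is the sum of $\ve^{-k-k'}P\theta(p)Q\theta'(p)$ over $p\in B(x,1)$, divided by the volume of the unit ball about $p$. All moments of $F_\ve(x)$ are bounded, by \eqref{e:bound}, Proposition \ref{p:basic}(a) and Lemma \ref{l:isl}.

Take $\rho$ large. By Proposition \ref{p:basic}(b), (G2) and Lemma \ref{l:isl}, with probability close to $1$ the ball $B(x,10\rho)$ is confining and all islands relevant to $F_\ve(x)$ lie in $B(x,\rho)$. On this event $F_\ve(x)$ is a function of the field and the coins in $B(x,10\rho)$.

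By (G2) and (F2), $F_\ve(x)$ converges in law to its Euclidean counterpart at each continuity point of the frame. So its mean converges to the integrand on the right. By (G1), the covariance of $F_\ve(x)$ and $F_\ve(x')$ tends to zero for $x\ne x'$. Dominated convergence now gives convergence of the integral in $L^2(\bP)$.
\end{proof}

The sum $\langle Z_0\theta,Y_0\theta'\rangle$ equals $(-1)^{k(m-k)}$ times the value on $S(\mu)$ of the Alexander--Whitney product of the cochains $\int*\theta'$ and $\int\theta$. For harmonic forms on a closed manifold it is therefore $\int\theta\wedge*\theta'$. Applying Lemma \ref{l:lln} to constant forms on a flat torus, we get
\begin{equation}\label{e:pair}
\lla Z_0\omega,Y_0\omega'\rra=(\omega,\omega'),\qquad\omega,\omega'\in\Lambda^k .
\end{equation}

\subsection{Stationary Hodge theory}
In this subsection $X=\bR^m$. Let $\mathcal L_k$ be the Hilbert space of stationary $k$-cochains of finite norm. Let $\mathcal E_k$ and $\mathcal E_k^*$ be the closures in $\mathcal L_k$ of $\{db\}$ and $\{\pa b\}$, where $b$ ranges over the local rules of the appropriate degree.

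By stationarity, $\lla db,c\rra=\lla b,\pa c\rra$ for $c\in\mathcal L_k$, and the sums converge absolutely. Every critical point satisfies the restriction defining local rules for some $\rho$, and bounded continuous local functions determine measures. So $\mathcal E_k^\perp$ consists exactly of the cycles in $\mathcal L_k$. Likewise $(\mathcal E_k^*)^\perp$ consists of the cocycles. Therefore
\begin{equation}\label{e:hodge}
\mathcal L_k=\mathcal E_k\oplus\mathcal E_k^*\oplus\eH_k,\qquad
\eH_k=\{h:\ dh=0,\ \pa h=0\}.
\end{equation}
The operator $d$ may be unbounded, and it is not clear a priori that $\eH_k$ is small.

\begin{lemma}\label{l:key}
If $h\in\eH_k$ and $\lla h,Y_0\omega\rra=0$ for all $\omega\in\Lambda^k$, then $h=0$.
\end{lemma}

\begin{proof}
For $k=0$, (F3) and ergodicity show that $h$ is a constant multiple of $\mathbf1$. Then \eqref{e:pair} gives $h=0$. For $k=m$, the same argument applied to $-f$ shows that $h$ is a constant multiple of $\mu$, and $\mu$ is $Y_0$ of the volume form. Assume from now on that $1\le k\le m-1$.

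\smallskip
\noindent\textbf{Step 1. A closed form with a sublinear primitive.}
Let $\psi$ be a smooth, even probability density supported in $B_1$. Define a smooth stationary $k$-form $\alpha_0$ by
\[
(\alpha_0,\theta)_{L^2}=\langle h,Y_0(\psi*\theta)\rangle
\]
for compactly supported $\theta$. By \eqref{e:chain} and $dh=0$, it is closed. By stationarity,
\[
\bE(\alpha_0(0),\omega)=\lla h,Y_0\omega\rra=0\qquad(\omega\in\Lambda^k).
\]
From \eqref{e:bound} and the Cauchy--Schwarz inequality,
\[
|\alpha_0(0)|^2\le C\Bigl(\sum_p\frac{h(p)^2}{(1+|p|)^{m+1}}\Bigr)
\Bigl(\sum_{|p|\le CW(p)}W(p)^{3m+1}\Bigr).
\]
The first factor is integrable, and the second has moments of all orders. So $\bE|\alpha_0(0)|^s<\infty$ for all $s<2$. Fix exponents
\begin{equation}\label{e:exp}
1<s<2<r<\frac{ms}{m-s}.
\end{equation}
By the ergodic theorem, a.s.\ $\alpha_0(L\,\cdot)\to0$ weakly in $L^s(B_4)$ as $L\to\infty$. The Poincar\'e homotopy operator of \cite{IL} maps $L^s(B_4)$ boundedly to $W^{1,s}(B_4)$, hence compactly to $L^r(B_4)$. It provides forms $\beta_0$ on $B_{4L}$ with
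\begin{equation}\label{e:sub}
d\beta_0=\alpha_0,\qquad\Bigl(L^{-m}\int_{B_{4L}}|\beta_0|^r\Bigr)^{1/r}=o(L).
\end{equation}
Put $\alpha=\psi*\alpha_0$ and $\beta_1=\psi*\beta_0$.

\smallskip
\noindent\textbf{Step 2. A chain homotopy.}
The Euclidean metric identifies the smoothed current $\psi*\psi*S(p)$ with a compactly supported form. Set
\[
Tp=Y_0\bigl(\psi*\psi*S(p)\bigr).
\]
By \eqref{e:chain}, $T$ is a chain map on finite chains. It preserves the augmentation, since $S^*(\mathbf1)$ is a fundamental cycle. By construction $\langle h,Tp\rangle=Z_0\alpha(p)$ for $p\in\Cr_k$.

By (F3), every reduced cycle bounds a finite chain. So, by induction on the index $j\le k$, we can choose finite chains $Kp$ with
\begin{equation}\label{e:K}
\pa Kp=p-Tp-K\pa p .
\end{equation}
We claim that $K$ can be chosen bounded away from the islands. Let $U'$ be the union, over all islands $I$, of the $(3\diam I)$-neighborhoods of $I$. Since $\diam I\ge2R$, the set $U'$ contains every simplex of $S$ or $S^*$ that involves a critical point lying in an island.

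Suppose that $p$ has distance at least $C_mR$ from $U'$, where $C_m$ is large. Then all cells near $p$ belong to tame points, and all simplices near $p$ are uncollapsed. So $Tp$ has bounded coefficients and is supported within a bounded multiple of $R$ from $p$. By induction, the same holds for the right side of \eqref{e:K}. By (F3), this cycle has a filling in a ball whose radius is larger by $3R$. Choose the filling of least norm. The boundary matrix in that ball is an integer matrix of bounded size with bounded entries. There are finitely many such matrices, so the filling has bounded norm.

There are at most $m$ induction steps, and the radii involved are multiples of $R$ depending only on $m$. Hence there is $A=A(m)$ with the following property. Call $p$ \emph{exterior} if it lies outside the $(\frac A2\diam I)$-neighborhood of every island $I$. Then for exterior $p$,
\begin{equation}\label{e:Kb}
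\operatorname{supp}Kp\subset B(p,C_mR),\qquad\|Kp\|_{\ell^2}\le C .
\end{equation}
This is the value of $A$ used in Lemma \ref{l:isl}. No bound on $Kp$ is needed at the other points.

\smallskip
\noindent\textbf{Step 3. Integration by parts.}
With probability tending to $1$ as $L\to\infty$, we have $W\le\sqrt L$ on $B_{4L}$. Pair \eqref{e:K} with $h$, and use $dh=0$. We find that on $B_{2L}$
\[
h=d\beta,\qquad\text{where }\beta(q)=Z_0\beta_1(q)+\langle h,Kq\rangle .
\]
Choose a point in each component of $U$. Let $\hat p$ be the chosen point of the component containing $p$, and let $\hat p=p$ if $p\notin U$. Take a nonnegative, nonzero $\chi_0\in C_0^\infty(B_1)$ and put $\chi(p)=\chi_0(\hat p/L)$. Since $\pa h=0$,
\begin{equation}\label{e:ibp}
\sum_p\chi(p)h(p)^2=\sum_{p,q}n(p,q)\bigl(\chi(p)-\chi(q)\bigr)h(p)\beta(q).
\end{equation}

Consider a nonzero term on the right. The points $p,q$ do not lie in the same component of $U$. So both are tame and $|p-q|\le R$. By Lemma \ref{l:isl}(a), $q$ is exterior. Moreover $|\chi(p)-\chi(q)|\le CW(q)/L$. Put
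\[
H(q)^2=\sum_{p\in B(q,C_mR)}h(p)^2 .
\]
By \eqref{e:Kb}, the right side of \eqref{e:ibp} is at most
\[
\frac CL\sum_{q\in B_{3L},\ q\text{ tame}}W(q)H(q)\Bigl(H(q)+\sup_{B(q,R)}|\beta_1|\Bigr).
\]
The sum of $H(q)^2$ is $O_\bP(1)L^m$, and so is the sum of any fixed power of $W(q)$. Since $W\le\sqrt L$, the first term in the bracket contributes $O_\bP(1)L^{m-1/2}$. By H\"older's inequality and \eqref{e:sub}, the second contributes $o(L^m)$ in probability. Here we use that $r>2$.

By the ergodic theorem, the left side of \eqref{e:ibp} divided by $L^m$ tends to $\lla h,h\rra\int\chi_0$. Hence $h=0$.
\end{proof}

\begin{proposition}\label{p:corr}
There are constants $a_k>0$ satisfying \eqref{e:dual} with the following property. For every $\tau>0$ there are linear maps $b,b'$ from $\Lambda^k$ to local rules such that, for all $\omega\in\Lambda^k$,
\[
\bigl\|(Z_0\omega+db_\omega)-a_k(Y_0\omega+\pa b'_\omega)\bigr\|_{\mathcal L_k}\le\tau|\omega| .
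\]
\end{proposition}

\begin{proof}
By \eqref{e:chain} and \eqref{e:bound}, $Z_0\omega$ is a cocycle and $Y_0\omega$ is a cycle in $\mathcal L_k$. Let $z_\omega$ and $y_\omega$ be their projections on $\eH_k$. By \eqref{e:hodge},
\[
Z_0\omega-z_\omega\in\mathcal E_k,\qquad Y_0\omega-y_\omega\in\mathcal E_k^* .
\]
So \eqref{e:pair} gives $\lla z_\omega,y_{\omega'}\rra=(\omega,\omega')$. By Lemma \ref{l:key}, the $y_\omega$ span $\eH_k$. Hence $z$ and $y$ are both isomorphisms $\Lambda^k\to\eH_k$.

The quadratic form $\lla z_\omega,z_\omega\rra$ is $O(m)$-invariant, and $\Lambda^k$ is irreducible. So this form equals $a_k|\omega|^2$ for some $a_k>0$, and $z_\omega=a_ky_\omega$. Approximating $Z_0\omega-z_\omega$ and $Y_0\omega-y_\omega$ for $\omega$ in a basis gives $b$ and $b'$.

Finally, replace $f$ by $-f$. This preserves the law and the islands. Up to signs, it transposes the complex and exchanges $Y_0\omega$ with $Z_0(*\omega)$. Hence $\lla y_\omega,y_\omega\rra=a_{m-k}|\omega|^2$. The left side also equals $|\omega|^2/a_k$, which proves \eqref{e:dual}.
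\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Fix $\tau>0$, and take $b,b'$ from Proposition \ref{p:corr} in every degree. On $k$-forms on $M$ define
\[
Z=Z_0+db+bd,\qquad Y=a_k\bigl(Y_0+\pa b'+b'\delta_X\bigr).
\]
The map $Z$ is chain homotopic to $Z_0$, so it induces the canonical isomorphism in cohomology. The adjoint of $d:C^k\to C^{k+1}$ for $(\cdot,\cdot)_\ve$ is
\[
d^*=\frac{a_k}{\ve^2a_{k+1}}\,\pa ,
\]
so that $L_k=d^*d$. Since $\delta_X=\ve^2\delta$, the identities \eqref{e:chain} give
\begin{equation}\label{e:int}
dZ=Zd,\qquad d^*Y=Y\delta .
\end{equation}

Now apply Lemma \ref{l:lln}. The terms $bd\theta$ and $b'\delta_X\theta$ have norm $O_\bP(1)\ve$. In $\mathcal L_k$, the cochains $db_\omega$ are orthogonal to all cycles, and the chains $\pa b'_\omega$ to all cocycles. So \eqref{e:pair} gives
\[
(Z\theta,Y\theta')_\ve\to(\theta,\theta')_{L^2}.
\]
Also, by Proposition \ref{p:corr}, $\|Z\theta-Y\theta\|_\ve$ converges to a number at most $C\tau\|\theta\|_{L^2}$.

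The spaces $\eP^k$ have countable bases. Letting $\tau=\tau(\ve)$ tend to $0$ slowly enough, we obtain maps that satisfy \eqref{e:int} and
\begin{equation}\label{e:close}
\|Z\theta-Y\theta\|_\ve\to0,\qquad(Z\theta,Z\theta')_\ve\to(\theta,\theta')_{L^2}
\qquad(\theta,\theta'\in\eP^k).
\end{equation}
For $k=0$ we also have $\|Z\theta-\theta|_{\Cr_0}\|_\ve\to0$.

\smallskip
(a) Let $\theta$ be the harmonic form of $\alpha$, and let $c$ be the cocycle of least norm in $\alpha$. The coboundary $Z\theta-c$ is orthogonal to $c$. By \eqref{e:int} it is also orthogonal to $Y\theta$. Hence
\[
\|Z\theta-c\|_\ve\le\|Z\theta-Y\theta\|_\ve\to0,
\]
and $\|c\|_\ve\to\|\theta\|_{L^2}$.

\smallskip
(b) We may assume that $\delta d\theta=\lambda\theta$. Put
\[
v=Z\theta-(1+\lambda)(1+L_k)^{-1}Y\theta .
\]
By \eqref{e:int}, $(Yd\theta,dv)_\ve=\lambda(Y\theta,v)_\ve$. Therefore
\[
\|v\|_\ve^2+\|dv\|_\ve^2=(Z\theta-Y\theta,v)_\ve+(Zd\theta-Yd\theta,dv)_\ve .
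\]
By \eqref{e:close}, $\|v\|_\ve\to0$, and so
\[
\bigl\|(1+L_k)^{-1}Z\theta-(1+\lambda)^{-1}Z\theta\bigr\|_\ve\to0 .
\]
Thus the spectral measure of $Z\theta$ concentrates at $\lambda$. This proves (b). \qed

\subsection{Proof of Theorem \ref{t:graph}}
We need one compactness statement.

\begin{lemma}\label{l:comp}
Given $E,\eta>0$, there is a finite dimensional space $\mathcal V\subset\eP^0$ with the following property. For small $\ve$, with probability at least $1-\eta$, every $c\in C^0$ with $\|dc\|_\ve^2\le E$ is within $\|\cdot\|_\ve$-distance $\eta$ of the restriction of an element of $\mathcal V$.
\end{lemma}

\begin{proof}
Choose a maximal $R$-separated set of sites $z\in X$. Let $\rho_z$ be the least integer $\rho\ge10R$ such that every cell meeting $B(z,\rho)$ has diameter at most $\rho/2$. Put
\[
V_z=\rho_z+\#\bigl(\Cr\cap B(z,2\rho_z)\bigr),\qquad
G_z^2=V_z\sum_{p\in\Cr_1\cap B(z,2\rho_z)}dc(p)^2 .
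\]
By Lemma \ref{l:isl} and Proposition \ref{p:basic}(a), $V_z$ has bounded moments of all orders.

The closed cells meeting $B(z,\rho_z)$ form a connected subcomplex of $B(z,2\rho_z)$, and its $1$-skeleton is connected. So $|c(p)-c(q)|\le G_z$ for all minima $p,q\in B(z,\rho_z)$. The closure of the cell through $z$ contains a minimum $p_z$, which lies within $\rho_z/2$ of $z$.

Take a partition of unity $(\phi_z)$ with bounded gradients, subordinate to the balls $B(z,2R)$. Set $F=\sum_zc(p_z)\phi_z$. Let $\widehat G_z$ be the maximum of $G_{z'}$ over sites $z'$ within $4R$ of $z$. For every point $y$ and every minimum $p$ in $\overline{B(z,R)}$,
\begin{equation}\label{e:F}
|\nabla_XF(y)|+|F(y)-c(p)|\le C\widehat G_z .
\end{equation}

If $p\in B(z,2\rho_z)$, then $V_z\ge\frac13(1+\dist(z,p))$. Summing first over $z$ gives
\begin{equation}\label{e:G}
\ve^m\sum_zV_z^{-m-2}G_z^2\le C\ve^m\langle dc,dc\rangle\le C\ve^2E .
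\end{equation}
Take $s,r$ as in \eqref{e:exp}. By \eqref{e:F}, \eqref{e:G} and H\"older's inequality, $\|\nabla_gF\|_{L^s(M,g)}=O_\bP(1)$, uniformly in $c$. By Rellich's theorem, with probability close to $1$ all the functions $F-\int F\,dV_g$ lie in a fixed compact subset of $L^r(M,g)$. So, up to an additive constant, $F$ is as close as we wish in $L^r$ to a member $\theta$ of a fixed finite subset of $\eP^0$. We absorb the constant in $\theta$.

There are at most $V_z$ minima in $\overline{B(z,R)}$. By \eqref{e:F} and H\"older's inequality,
\[
\|c-\theta|_{\Cr_0}\|_\ve^2\le C\ve^m\sum_zV_z\widehat G_z^2
+O_\bP(1)\bigl(\|F-\theta\|_{L^r}^2+\ve^2\|\nabla_g\theta\|_\infty^2\bigr).
\]
By \eqref{e:G}, the first term is at most $C\ve^2E\max_zV_z^{m+3}$. It tends to zero because all moments of $V_z$ are bounded. Let $\mathcal V$ be the span of the finite set and the constants.
\end{proof}

Let $E>0$ not be an eigenvalue of $\Delta_g$. Let $\Pi_\ve$ and $\Pi$ be the spectral projections of $L_0$ and $\Delta_g$ on $[0,E]$. By Lemma \ref{l:comp}, every unit vector in the range of $\Pi_\ve$ is close to $Z\theta$ for some $\theta\in\mathcal V$ of bounded norm. By Theorem \ref{t:main}(b), $\Pi_\ve Z\theta-Z\Pi\theta\to0$ uniformly for such $\theta$.

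Hence, with probability tending to $1$, the two projections have the same rank. Moreover, the range of $\Pi_\ve$ is asymptotically spanned by the almost orthonormal vectors $\Psi_j|_{\Cr_0}$ with $\lambda_j<E$. This holds for every such $E$, so eigenvalues and spectral projections converge. Since $\ve^m\nu\to a_0$, we have
\[
\kappa\nu^{2/m}\pa d=(1+o(1))L_0,\qquad(c,c')_\ve=(1+o(1))\nu^{-1}\langle c,c'\rangle .
\]
Both assertions of the theorem follow. \qed

\subsection{Proof of Corollary \ref{c:rec}}
Let $H_t$ be the heat kernel of $M$. By Varadhan's formula \cite{V}, $-4t\log H_t\to\dist_g^2$ uniformly as $t\to0$. Fix a small $t$, and let $\varphi(\lambda)$ be $e^{-t\lambda}$ cut off at a large value of $\lambda$. Then $K_\varphi/H_t$ is uniformly close to $1$, and the first assertion follows from \eqref{e:kernel}.

For the second assertion, recall Gromov's reconstruction theorem \cite[\S$3\frac12$.5]{Gr}. It gives an integer $j$ such that the matrices of squared distances between $j$ independent uniform points have different laws on $M$ and $M'$. Choose a bounded Lipschitz function whose two expectations differ. Average it over all $j$-tuples of vertices, with $-4t\log|\Phi|$ in place of squared distance. The same $t$ and $\varphi$ can be used for both manifolds.

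The minima equidistribute, because $(Z\theta,Z1)_\ve\to\int\theta\,dV_g$. So for small $\eta$ this average concentrates in disjoint intervals for $M$ and $M'$. It depends only on the abstract graph. \qed

\section{Some examples}\label{s:ex}

\begin{ex}
Let $m=2$. Then $a_1=1$ and $\kappa=1$, so
\[
\#\{\text{vertices of }G^\ve\}\cdot\lambda_j(G^\ve)\longrightarrow\lambda_j .
\]
The limit involves no constant, and it is the same for all weights satisfying $(*)$. Applying this to $-u^\ve$ gives the low spectrum of $d\pa$ on $C^2$. The nonzero spectrum of $\pa d+d\pa$ on $C^1$ is the union of the nonzero spectra on $C^0$ and $C^2$. So on a surface the low spectrum converges in every degree, with the correct multiplicities.
\end{ex}

\begin{ex}
Let $m=2k$. The integer Morse complex determines the image of $H^k(M;\mathbb Z)$ in $H^k(M;\bR)$, and also the norm $\|\cdot\|_{\rm Morse}$. It therefore determines a flat torus. By Theorem \ref{t:main}(a), this torus converges without rescaling to the Jacobian torus of $M$ in degree $k$, with its Hodge metric.
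\end{ex}

\begin{ex}
Take Milnor's isospectral flat $16$-tori \cite{Mi}, scaled to volume $1$. By Theorem \ref{t:graph}, their Morse graphs have the same limiting low spectrum. By Corollary \ref{c:rec}, a single graph still identifies its torus with probability tending to $1$.
\end{ex}

\appendix

\section{The random gradient flow}\label{a:flow}

We prove Proposition \ref{p:basic}.

\smallskip
\noindent(a) Finiteness of all moments was proved in \cite{GS,AL}. We need uniformity in $\ve$, so we give a short argument by polynomial approximation, in the manner of Yomdin \cite{Y}.

Work in normal coordinates, and fix an integer $j\ge2$. Let $\sigma(y)$ be the least singular value of the coordinate Hessian of $f$ at $y$. Put
\[
D=1+\|f\|_{C^{j+2}(B_3)},\qquad
\eta=\min\Bigl(1,\ \min_{|y|\le2}\bigl(|\nabla f(y)|+\sigma(y)\bigr)\Bigr).
\]
The variable $D$ has uniform Gaussian tails. Since $w>0$, (G2) shows that $(\nabla f(y),\nabla^2f(y))$ is uniformly nondegenerate. So the set $\{y\in B_3:|\nabla f|+\sigma\le Ct\}$ has expected volume $O(t^{m+1})$. If $\eta\le t<1$ and $D\le a$, this set contains a ball of radius $t/a$. Hence
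\[
\bP(\eta\le t,\ D\le a)\le Ca^mt .
\]
It follows that $f$ is a.s.\ Morse. It also follows that $\Theta=D/\eta$ satisfies $\bP(\Theta>t)\le C_jt^{-1/2}$.

Cover $B_1$ by cubes of side $c\Theta^{-2/j}$. On the double of each cube, $\nabla f$ differs in $C^1$ from its Taylor polynomial of degree $j$ by at most a small multiple of $\eta^2/D$. The zeros of $\nabla f$ are $c\eta/D$-separated, and $\sigma\ge\eta$ at each of them. By the inverse function theorem, the zeros in the cube give distinct nondegenerate zeros of the Taylor polynomial. By B\'ezout's theorem there are at most $j^m$ of these.

So $B_1$ contains at most $C_j\Theta^{2m/j}$ critical points. Since $j$ is arbitrary, (a) follows.

\smallskip
\noindent(b) For $z\in\mathbb Z^m$, let $\zeta_z$ be the infimum of $\int_\gamma|\nabla f|\,ds$ over curves crossing the annulus $B(z,2m)\setminus B(z,m)$. Critical points are isolated, so $\zeta_z>0$ a.s. By (G1), these identically distributed variables have finite range of dependence.

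Choose $\eta>0$ so that $\bP(\zeta_0<\eta)$ is sufficiently small. Consider self-avoiding paths in $\mathb Z^m\cap B_{11R}$, with diagonal steps allowed, of length at least $cR$. Counting paths shows that, outside an event of probability $O(e^{-c'R})$, each of them has $\zeta_z\ge\eta$ at half of its sites or more.

A curve in $\overline{B_{10R}}$ of diameter at least $R/2$ crosses the annuli of all the sites of such a path. A fixed fraction of the annuli with $\zeta_z\ge\eta$ are disjoint. So $\int_\gamma|\nabla f|\,ds\ge c''\eta R$. On the other hand, $2\max_{\overline{B_{10R}}}|f|<c''\eta R$ outside an event of probability $O(e^{-cR})$.

\smallskip
\noindent(c) Since $w>0$, the Cameron--Martin space is dense in $C^\infty(M)$. In the Euclidean case it is dense in $C^\infty$ of every ball, and flow lines are bounded by (b).

Let $\gamma$ be a connecting orbit of a Morse function $f_0$. The linearized flow equation along $\gamma$ is Fredholm \cite{Sc}. Its cokernel consists of the exponentially decaying solutions $\xi$ of the adjoint equation. For such $\xi$, the product $(\xi,\dot\gamma)$ is constant and hence zero. A variation $h$ of $f_0$ acts on the cokernel by
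\[
\xi\longmapsto\int_\bR\bigl(\xi(t),\nabla h(\gamma(t))\bigr)\,dt .
\]
If $\xi\ne0$, this integral is nonzero for a suitable $h$. Take $h$ to vanish on $\gamma$, with gradient along $\gamma$ equal to $\xi$ times a bump function.

By density, some finite dimensional subspace $\mathcal V$ of the Cameron--Martin space makes the equation with parameter in $\mathcal V$ regular at $(f_0,\gamma)$. It stays regular in a neighborhood of this pair. Countably many such neighborhoods cover all pairs.

On each translate of $\mathcal V$, Sard's theorem shows that the functions with a nontransverse orbit in the given neighborhood form a Lebesgue null set. The conditional laws of $f$ on these translates are nondegenerate Gaussians. Fubini's theorem completes the proof. \qed

\section{The size of the islands}\label{a:isl}

We prove Lemma \ref{l:isl}. Choose a maximal $R$-separated set of sites in $X$. For small $\ve$, volume comparison shows that at most $e^{Cj}$ sites lie within distance $jR$ of any point, for all $j\ge1$. Here $C$ depends only on $m$.

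Call a site $z$ \emph{good} if $B(z,10R)$ is confining and contains at most $N$ critical points, and if $|n(p,q)|\le N$ for all $p,q\in B(z,5R)$. Otherwise call it \emph{bad}. This event depends only on $f$ in $\overline{B(z,10R)}$.

Let $\epsilon_0>0$. Choose first $R$ and then $N$ large, so that a site in $\bR^m$ is bad with probability less than $\epsilon_0/2$. This is possible by Proposition \ref{p:basic}. By (G2) and (F2), a site in $M$ is then bad with probability less than $\epsilon_0$ for small $\ve$. By (G1), for every finite set $F$ of sites,
\begin{equation}\label{e:prod}
\bP(\text{all sites of }F\text{ are bad})\le\epsilon_0^{\,c|F|},\qquad c=c(m).
\end{equation}

Let $U_0$ be the union of the balls $B(z,2R)$ over the bad sites. Define $U_{i+1}$ as the union of the $(A\diam V)$-neighborhoods of the components $V$ of $U_i$. Set $U=U_2$.

Every critical point within distance $R$ of a good site is tame. So a wild point $p$ lies in a component $V$ of $U_0$. Every flow line of diameter greater than $R$ also lies in $U_0$. Hence $\ell(p)\le\diam V$, and $B(p,\ell(p)+R)\subset U_1$. Each island therefore lies in a component of $U_1$. This proves (a).

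For (b), we prove the following claim for $i=0,1,2$, with constants depending only on $m$ and $A$.

\smallskip
\emph{If $x,y$ lie in one component of $U_i$, then this component contains a set $F$ of bad sites such that $|F|\ge c_i(1+\dist(x,y)/R)$, and $F\cup\{x\}$ is spanned by a tree of length at most $C_iR|F|$.}
\smallskip

The claim for a given $i$ yields an exponential tail for the components of $U_i$. Indeed, walking around the tree lists a set $F$ of size $j$ by jumps of total length at most $2C_iRj$. So, for $x$ in a given ball of radius $R$, there are at most $C^j$ possible sets. By \eqref{e:prod}, some component meeting that ball has diameter greater than $tR$ with probability at most
\[
\sum_{j\ge c_it/2}\bigl(C\epsilon_0^{\,c}\bigr)^j\le Ce^{-ct},
\]
provided $\epsilon_0$ is small. In particular, all components of $U_i$ are a.s.\ bounded.

For $i=0$, take for $F$ the centers of a chain of distinct overlapping balls joining $x$ to $y$.

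To pass from $i$ to $i+1$, choose distinct components $V_1,\dots,V_l$ of $U_i$ whose enlargements overlap consecutively and join $x$ to $y$. Then $\dist(x,y)\le C\sum_j\diam V_j$. Apply the claim to an almost diametral pair in each $V_j$. We obtain disjoint sets $F_j\subset V_j$ with $|F_j|\ge c\diam V_j/R$. Consecutive sets are at distance at most $CR(|F_j|+|F_{j+1}|)$, and $x$ is within $CR|F_1|$ of $F_1$. So $F=\bigcup_jF_j$ has the required properties. This proves the claim, and (b) follows. \qed

\end{document}
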